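\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{esint}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\dist}{dist}
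\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Regularity of 2D weak solutions with arbitrary viscosity contrast]{Regularity of Lions' weak solutions of the two-dimensional inhomogeneous Navier--Stokes equations with arbitrary viscosity contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite-energy weak solution of the two-dimensional evolutionary Navier--Stokes equations with density-dependent viscosity satisfies the energy equality, and that for positive times its velocity is H\"older continuous and belongs to $W^{1,q}$ for some $q>2$. An initial velocity in $H^1$ stays bounded in $H^1$. The density is merely bounded and may vanish, and neither the data nor the oscillation of the viscosity need be small. Up to the endpoint, our estimates hold in the optimal range of exponents $q$, which is that of the stationary fourth-order equation for the stream function.
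\end{abstract}

\maketitle
\tableofcontents

\section{Main results}
We study the evolutionary inhomogeneous incompressible Navier--Stokes equations on a bounded Lipschitz domain $\Omega\subset\R^2$:
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\d_t(\rho u)+\di(\rho u\otimes u)-\di(\mu Su)+\nabla\Pi=0,\quad (t,x)\in(0,\infty)\times\Omega,\\
&\d_t\rho+\di(\rho u)=0,\quad \di u=0,\\
&u|_{\d\Omega}=0,\quad (\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\end{aligned}
\right.
\end{equation}
Here $\rho\geq0$ is the density, $u$ the velocity, $\Pi$ the pressure, and $Su=\nabla u+(\nabla u)^T$. The viscosity is
\begin{equation}\label{mu}
\mu=b(\rho),\qquad b\in C([0,\infty);[\mu_*,\mu^*]),\quad 0<\mu_*\leq\mu^*<\infty,
\end{equation}
and no restriction is placed on the ratio $\mu^*/\mu_*$.

We write $\nabla^\perp=(\d_2,-\d_1)^T$, $V=\{v\in H^1_0(\Omega;\R^2):\di v=0\}$, and
$$
|v|_\rho^2=\int_\Omega\rho|v|^2\,dx,\qquad a_\mu(v,\phi)=\frac12\int_\Omega\mu Sv:S\phi\,dx.
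$$
For $v\in V$ one has $\mu_*\|\nabla v\|_{L^2}^2\leq a_\mu(v,v)\leq\mu^*\|\nabla v\|_{L^2}^2$. Functions on $\Omega$ are extended by zero when needed.

After a review of earlier results in Subsection \ref{subs:works}, we state the \emph{regularity} theorem for weak solutions, Theorem \ref{thm}, in Subsection \ref{subs:result}. Its proof occupies Section \ref{proof}, and Appendix \ref{app:T} carries it over to the torus and to the whole plane.

Subsection \ref{subs:sharp} establishes the \emph{optimality} of the range of exponents in Theorem \ref{thm2}. An explicit example with piecewise-constant viscosity, which bounds this range, is computed in Appendix \ref{example}.

Subsection \ref{subs:discussion} describes the method and the origin of its ingredients.

\subsection{Related works}\label{subs:works}
P.-L. Lions \cite{Lions} constructed global weak solutions of \eqref{NS} for bounded densities and data of finite energy. He left their regularity and their uniqueness open, even in dimension two \cite[pp.~31--32]{Lions}. For \emph{constant} viscosity there is by now an extensive theory; see Danchin and Mucha \cite{DM}, Hao, Shao, Wei and Zhang \cite{HSWZ}, and their references.

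For \emph{variable} viscosity the basic result is due to Desjardins \cite{Desjardins}. On the torus he obtained weak solutions with $u\in L^\infty(0,T;H^1)$ and $\sqrt\rho\,\d_tu\in L^2(0,T;L^2)$ from data $u_0\in H^1$, under the assumption
\begin{equation}\label{small}
\inf_{c>0}\Bigl\|\frac{b(\rho_0)}{c}-1\Bigr\|_{L^\infty}\ll1.
\end{equation}
The work closest to ours is the recent paper of Peng and Wang \cite{PW}. Still under \eqref{small}, they construct from data $u_0\in L^2$ a weak solution which for positive times satisfies Desjardins' bounds and $\nabla u\in L^\infty_tL^q_x$ for a range of $q$. They treat the torus, smooth bounded domains and the plane.

With more regular initial densities, and a smallness condition on the viscosity oscillation, global well-posedness was proved by Abidi and Zhang \cite{AZ}, Paicu and Zhang \cite{PZ}, Gancedo and Garc\'ia-Ju\'arez \cite{GG}, and Fan, L\"u and Wang \cite{FLW}. Liao and Zimmermann \cite{LZ} allow large viscosity jumps, but require tangential regularity of the viscosity and a small initial velocity. The large-data theorem of Yuan, Zhang and Zhou \cite{YZZ} concerns a modified system.\footnote{Global regularity for large data is also announced in the preprint \cite{pre16}. The later papers \cite{LZ,PW} list the problem as open, and we make no use of that preprint.}

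The \emph{stationary} system was solved for arbitrary $\mu^*/\mu_*$ by He and Liao \cite{HL}. They write $u=\nabla^\perp\Phi$, which turns the viscous term into $L_\mu\Phi$ with
\begin{equation}\label{Lmu}
L_\mu=\cD^*\mu\cD,\qquad \cD\Phi=\bigl((\d_{22}-\d_{11})\Phi,\ 2\d_{12}\Phi\bigr),
\end{equation}
and they use that this fourth-order operator is elliptic for every measurable $\mu$ with values in $[\mu_*,\mu^*]$. They also point out that its solutions can have low integrability when $\mu^*/\mu_*$ is large. Liao and Zimmermann \cite{LZ} derived from the ellipticity an $L^{2+\epsilon}$ estimate on $\R^2$, of the type found by Meyers \cite{Meyers} for second-order equations.

We show that this small stationary gain is enough for the evolutionary problem. In this way \eqref{small} is removed from the $H^1$ and $W^{1,q}$ theory, and the result applies to all weak solutions.

\subsection{Regularity results}\label{subs:result}

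\subsubsection{Weak solutions}
We fix $\rho^*>0$ and assume that
\begin{equation}\label{data}
0\leq\rho_0\leq\rho^*,\qquad u_0\hbox{ lies in the closure of $V$ in }L^2(\rho_0\,dx).
\end{equation}
We put $E_0=|u_0|_{\rho_0}^2$. The second condition loses no generality, since the definition below only sees the orthogonal projection of $u_0\in L^2(\rho_0\,dx)$ onto that closure.

\begin{definition}[Weak solutions]\label{def}
A pair $(\rho,u)$ is a weak solution of \eqref{NS} if, for every $T>0$,
$$
\rho\in C([0,T];L^1_{\rm loc}),\quad 0\leq\rho\leq\rho^*,\quad u\in L^2(0,T;V),\quad\sqrt\rho\,u\in L^\infty(0,T;L^2),
$$
the density equation holds in the sense of distributions with $\rho(0)=\rho_0$, and for almost every $t>0$ and all $\phi\in V$
$$
\int_\Omega(\rho u)(t)\cdot\phi\,dx=\int_\Omega\rho_0u_0\cdot\phi\,dx+\int_0^t\Bigl(\int_\Omega\rho u\cdot(u\cdot\nabla\phi)\,dx-a_\mu(u,\phi)\Bigr)d\tau .
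$$
\end{definition}

This is the usual distributional formulation, because divergence-free fields in $C_c^\infty(\Omega)$ are dense in $V$. It includes the solutions of \cite{Lions}. No energy inequality is assumed.

\subsubsection{The stationary exponent}
Let $\mu:\Omega\to[\mu_*,\mu^*]$ be measurable, let $g\in L^2(\Omega;\R^2)$, and let $z\in V$ solve the Stokes problem
\begin{equation}\label{Stokes}
a_\mu(z,\phi)=\int_\Omega g\cdot\phi\,dx\quad\hbox{for all }\phi\in V.
\end{equation}
Since $a_\mu(\nabla^\perp\Phi,\nabla^\perp\psi)=\int\mu\,\cD\Phi\cdot\cD\psi\,dx$, the stream function of $z$ satisfies $L_\mu\Phi=-\nabla^\perp\cdot g$. We define $p_*=p_*(\Omega,\mu^*/\mu_*)\in[2,\infty]$ as the supremum of the exponents $p\geq2$ for which
\begin{equation}\label{GN}
\|\nabla z\|_{L^p}\leq C\|\nabla z\|_{L^2}^{\frac2p}\|g\|_{L^2}^{1-\frac2p}
\end{equation}
holds with one constant $C$ for all such $\mu$ and $g$. By H\"older's inequality, \eqref{GN} holds for every $p\in[2,p_*)$. The following Meyers-type lemma is proved in Subsection \ref{subs:Meyers}.

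\begin{lemma}\label{Meyers}
For every value of $\mu^*/\mu_*$ we have $p_*>2$.
\end{lemma}

\subsubsection{The main theorem}

\begin{theorem}[Regularity of weak solutions]\label{thm}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, assume \eqref{mu} and \eqref{data}, and let $(\rho,u)$ be any weak solution of \eqref{NS}. After a modification of $u$ on a null set, the following statements hold.
\begin{enumerate}[(i)]
\item The velocity is H\"older continuous on $[\tau,T]\times\overline\Omega$ for all $0<\tau<T<\infty$.
\item For every $t>0$,
\begin{equation}\label{EE}
\frac12|u(t)|_{\rho(t)}^2+\int_0^ta_\mu(u,u)\,d\tau=\frac12E_0.
\end{equation}
\item For $2\leq q<p_*$ there is a constant $C=C(\Omega,\rho^*,\mu_*,\mu^*,q)$ such that
\begin{equation}\label{est1}
\|\nabla u(t)\|_{L^q}\leq Ce^{CE_0}\,t^{\frac1q-1}E_0^{\frac12}\quad\hbox{for all }t>0.
\end{equation}
If $u_0\in V$, then also
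\begin{equation}\label{est2}
\|\nabla u(t)\|_{L^q}\leq Ce^{CE_0}\,t^{\frac1q-\frac12}\|\nabla u_0\|_{L^2}\quad\hbox{for all }t>0.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
For $q=2$, \eqref{est2} is Desjardins' $H^1$ bound without the hypothesis \eqref{small}. By \eqref{EE} and Poincar\'e's inequality the energy decays exponentially. Applying \eqref{est1} from time $t/2$, we see that $\|\nabla u(t)\|_{L^q}$ and $\|u(t)\|_{L^\infty}$ decay exponentially as well.

The theorem makes no assertion about uniqueness or about Lipschitz bounds for $u$. Nor does it assert that $\sqrt\rho\,\d_tu\in L^2$, which is known under \eqref{small}.
\end{remark}

\subsection{Optimality of the exponent}\label{subs:sharp}
The restriction $q<p_*$ cannot be relaxed, apart from the endpoint, even for small data without vacuum.

\begin{theorem}[Optimality]\label{thm2}
\begin{enumerate}[(i)]
\item Let $\Omega$ be smooth, and let $b([\rho_*,\rho^*])=[\mu_*,\mu^*]$ for some $\rho_*\in(0,\rho^*)$. Let $p_*<q<\infty$ and $C,\kappa_0>0$. Then there are data with $\rho_*\leq\rho_0\leq\rho^*$, $u_0\in V$ and $\|\nabla u_0\|_{L^2}\leq\kappa_0$ for which no weak solution satisfies \eqref{est1} with this $C$.
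\item If $K=(\mu^*/\mu_*)^{1/2}>1$, then
\begin{equation}\label{upper}
p_*\leq\frac{2}{1-\lambda_0},\qquad\lambda_0=\frac{3}{K+K^{-1}+\sqrt{K^2+K^{-2}-1}}\in(0,1).
\end{equation}
In particular $p_*$ is finite, and $p_*\to2$ as $K\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (ii) is proved in Appendix \ref{example}. Suppose that (i) fails for some $q,C,\kappa_0$. Given a measurable $\mu:\Omega\to[\mu_*,\mu^*]$, put $\rho_0(x)=\min\{r\in[\rho_*,\rho^*]:b(r)=\mu(x)\}$. Let $A$ be the positive self-adjoint operator defined by the form $a_\mu$ on the closure of $V$ in $L^2(\rho_0\,dx)$.

For $y\in V$ and small $\kappa>0$, let $(\rho^\kappa,u^\kappa)$ be a weak solution with data $(\rho_0,\kappa y)$ which satisfies \eqref{est1}. By \eqref{EE}, $u^\kappa/\kappa$ is bounded in $L^\infty(0,\infty;L^2)\cap L^2(0,\infty;V)$. Thus $u^\kappa\to0$, and the stability theorem for the transport equation (Theorem \ref{DL} below) gives $\rho^\kappa\to\rho_0$ and $b(\rho^\kappa)\to\mu$ in $C([0,T];L^1)$. Passing to the limit in the weak formulation, we find $u^\kappa/\kappa\rightharpoonup e^{-tA}y$. By lower semicontinuity,
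$$
\|\nabla e^{-tA}y\|_{L^q}\leq Ct^{\frac1q-1}|y|_{\rho_0}.
$$
Now let $z$ solve \eqref{Stokes}, so that $|Az|_{\rho_0}\leq\rho_*^{-1/2}\|g\|_{L^2}$. The last estimate at time $t/2$, with $y=Ae^{-tA/2}z$, yields
$$
\|\nabla Ae^{-tA}z\|_{L^q}\leq C't^{\frac1q-1}\min\bigl\{\|g\|_{L^2},\ t^{-\frac12}\|\nabla z\|_{L^2}\bigr\},
$$
where $C'$ is independent of $\mu$. Since $z=\int_0^\infty Ae^{-tA}z\,dt$, integration in $t$ gives \eqref{GN} with exponent $q$. This contradicts $q>p_*$.
\end{proof}

\subsection{Discussion of the method}\label{subs:discussion}
The usual $H^1$ estimate comes from testing the momentum equation with $\d_tu+u\cdot\nabla u$. It produces the term $\int\Pi\det\nabla u\,dx$, in which $\Pi$ is in general no more integrable than $\nabla u$. One therefore wants \eqref{GN} with $p=3$, and by \eqref{upper} this is false for $K\geq5$. General parabolic theory does not help either: in two dimensions, parabolic systems with bounded measurable coefficients can develop discontinuities \cite{Mooney}.

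If $\rho$ and $\mu$ do not depend on time, the linear Stokes evolution is easy to treat. The time derivative solves the same equation, and \eqref{GN} applies on each time slice, as in the argument of Ne\v cas and \v Sver\'ak \cite{NecasSverak}. The coefficients of \eqref{NS} are independent of time in Lagrangian coordinates, but the flow of an $H^1$ field is too rough for a change of variables. On a short time interval we replace the flow by a bi-Lipschitz map that agrees with it outside a small set. We use this map to transport solutions of the problem with frozen coefficients. The errors on the small set are controlled as soon as \eqref{GN} holds for some $p>2$. A Campanato iteration in the time variable alone then gives the theorem.

Several ingredients are borrowed. The reduction to $L_\mu$ is from \cite{HL}. Lipschitz bounds for a Sobolev flow on large sets, by means of the maximal function, go back to Crippa and De Lellis \cite{CD}, and our extension of the flow is a variant of the Lipschitz truncation of Acerbi and Fusco \cite{AF}. Our commutator estimates play the role that the Hardy--BMO duality plays in \cite{LSZ,PW}. The energy equality is obtained by duality, in the spirit of Galdi \cite{Galdi}, combined with the self-improvement of Muckenhoupt weights \cite{CF}.

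\section{Proof of Theorem \ref{thm}}\label{proof}
We first prove Lemma \ref{Meyers}. Subsections \ref{subs:flow}--\ref{subs:compare} develop the comparison with frozen coefficients for a linear problem. We deduce the energy equality in Subsection \ref{subs:energy} and the regularity in Subsection \ref{subs:reg}.

Since $\Omega$ is bounded and Lipschitz, there is $c_0\in(0,\frac12]$ such that
\begin{equation}\label{density}
|B_r(x)\setminus\Omega|\geq c_0|B_r(x)|\quad\hbox{for all }x\notin\Omega,\ r>0,
\end{equation}
and a function in $H^1(\R^2)$ that vanishes almost everywhere outside $\Omega$ belongs to $H^1_0(\Omega)$.

\subsection{The stationary estimate}\label{subs:Meyers}
\begin{proof}[Proof of Lemma \ref{Meyers}]
Write $z=\nabla^\perp\Phi$ on $\R^2$. Then $\Phi$ is constant on each of the finitely many components of $\R^2\setminus\Omega$. Choose $R_0$ so that a disc of radius $2R_0$ meets at most one of them. Fix a disc $B_{2R}$ with $R\leq R_0$. On it we write $g=\di G$, where $G$ is the gradient of the Newtonian potential of $g1_{B_{2R}}$. Then $\|G\|_{L^4(B_{2R})}\leq CR^{1/2}\|g\|_{L^2(B_{2R})}$.

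Let $B_{2r}\subset B_{2R}$ be any disc. If $B_{3r/2}\subset\Omega$, let $\Psi$ be $\Phi$ minus the affine function for which $\Psi$ and $\nabla\Psi$ have mean zero on $B_{2r}$. Otherwise let $\Psi$ be $\Phi$ minus its value on $B_{2r}\setminus\Omega$. The Sobolev--Poincar\'e inequality, together with \eqref{density} in the second case, shows that $H=r^{-1}|\nabla\Psi|+r^{-2}|\Psi|$ satisfies
$$
\Bigl(\fint_{B_{2r}}H^2\Bigr)^{\frac12}\leq C\fint_{B_{2r}}|\nabla z|.
$$
Let $\chi$ be the square of a standard cut-off function supported in $B_{3r/2}$ and equal to $1$ on $B_r$. In both cases $\nabla^\perp(\chi^2\Psi)\in V$, and therefore
$$
\int\mu\,\cD\Psi\cdot\cD(\chi^2\Psi)\,dx=-\int G:\nabla\nabla^\perp(\chi^2\Psi)\,dx.
$$
We have $|\nabla^2(\chi^2\Psi)-\chi^2\nabla^2\Psi|\leq C\chi H$. Moreover, the identity $\|\cD(\chi\Psi)\|_{L^2}=\|\nabla^2(\chi\Psi)\|_{L^2}$ gives $\|\chi\nabla^2\Psi\|_{L^2}\leq\|\chi\cD\Psi\|_{L^2}+C\|H\|_{L^2(B_{2r})}$. By Young's inequality,
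$$
\fint_{B_r}|\nabla z|^2\leq C\Bigl(\fint_{B_{2r}}|\nabla z|\Bigr)^2+C\fint_{B_{2r}}|G|^2.
$$
Gehring's lemma \cite[Chapter V]{Giaquinta} improves this reverse H\"older inequality: there is $p\in(2,4]$, depending only on $\Omega,\mu_*,\mu^*$, such that
$$
\|\nabla z\|_{L^p(B_R)}\leq CR^{\frac2p-1}\bigl(\|\nabla z\|_{L^2(B_{2R})}+R\|g\|_{L^2(B_{2R})}\bigr).
$$
Summing over a covering with bounded overlap gives the same inequality with all norms taken over $\Omega$. Since $\|\nabla z\|_{L^2}\leq C\|g\|_{L^2}$, for $z\neq0$ we may take $R=c\|\nabla z\|_{L^2}/\|g\|_{L^2}\leq R_0$. This proves \eqref{GN}.
\end{proof}

For the rest of this section we fix
$$
2\leq q<p<p_*,\qquad\theta=\frac12-\frac1p\in\Bigl(0,\frac12\Bigr).
$$
Unless stated otherwise, constants depend only on $\Omega,\rho^*,\mu_*,\mu^*,p,q$.

\subsection{A bi-Lipschitz substitute for the flow}\label{subs:flow}
We call $(\rho,\mu,u)$ a \emph{background} on a compact interval $I$ if $u\in L^2(I;V)$, and $\rho,\mu\in C(I;L^1)$ take values in $[0,\rho^*]$ and $[\mu_*,\mu^*]$ respectively and both solve $\d_tf+\di(fu)=0$. By Hardy's inequality their extensions by zero solve this equation on $\R^2$. We recall the following facts.

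\begin{theorem}[DiPerna--Lions, \cite{DL}]\label{DL}
Let $u\in L^2(I;V)$ and $t_0\in I$. There are measure-preserving maps $X(t)$, $t\in I$, equal to the identity outside $\Omega$, such that for almost every $x$
$$
X(t,x)=x+\int_{t_0}^tu(\tau,X(\tau,x))\,d\tau\quad\hbox{for all }t\in I.
$$
The bounded solutions of $\d_tf+\di(fu)=0$ belong to $C(I;L^1_{\rm loc})$ and are characterised by $f(t)\circ X(t)=f(t_0)$. If $u_n\to u$ in $L^2(I;V)$, and uniformly bounded solutions $f_n$ for the fields $u_n$ converge in $L^1_{\rm loc}$ at one time, then they converge in $C(I;L^1_{\rm loc})$ to the corresponding solution for $u$.
\end{theorem}

In particular $(\rho,b(\rho),u)$ is a background whenever $(\rho,u)$ is a weak solution. Until the end of Subsection \ref{subs:compare} we fix a background on $I=[s,t_0]$, normalise the flow at the \emph{final} time $t_0$, and write
$$
\bar\rho=\rho(t_0),\qquad\bar\mu=\mu(t_0).
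$$

\begin{lemma}\label{flow}
Let $\delta>0$ satisfy $\int_I\|\nabla u\|_{L^2}\,dt\leq\delta$. There are an open set $O\subset\Omega$ with $|O|\leq C\delta^2$ and a field $\xi\in H^1(I;H^1_0(\Omega;\R^2))$ such that $Z(t)=\id+\xi(t)$ has the following properties for $2\leq r<\infty$.
\begin{enumerate}[(a)]
\item For every $t$, $Z(t)=X(t)$ almost everywhere outside $O$, and
$$
\|\nabla\xi(t)\|_{L^\infty}\leq\frac12,\quad\|\nabla\xi(t)\|_{L^r}\leq C\delta^{\frac2r},\quad\|\xi(t)\|_{L^2}\leq C\int_I\|u\|_{L^2}\,d\tau.
$$
Thus $Z(t)$ is a bi-Lipschitz map of $\Omega$ onto itself. We denote its inverse by $Y(t)$.
\item For almost every $t$, the field $\tilde u=\d_t\xi\circ Y$ satisfies
$$
\|\nabla\tilde u\|_{L^2}\leq C\|\nabla u\|_{L^2},\qquad\|u-\tilde u\|_{L^r}\leq C_r\delta^{\frac2r}\|\nabla u\|_{L^2}.
$$
\item For every $t$ and every $f\in H^1_0(\Omega)$,
$$
\|f\circ X(t)-f\circ Z(t)\|_{L^2}\leq C\delta\|\nabla f\|_{L^2}.
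$$
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1. The good trajectories.}
Let $M$ be the Hardy--Littlewood maximal operator. For $f\in H^1_0(\Omega)$ and a Lebesgue point $x$ of $f$ one has $\fint_{B_r(x)}|f-f(x)|\leq Cr\,M|\nabla f|(x)$. It follows that at Lebesgue points
\begin{equation}\label{pointwise}
|f(x)-f(y)|\leq C|x-y|\bigl((1_\Omega M|\nabla f|)(x)+(1_\Omega M|\nabla f|)(y)\bigr).
\end{equation}
For $x,y\in\Omega$ this is the classical inequality, see \cite{Hajlasz}. For $x\in\Omega$ and $y\notin\Omega$, take $r=2|x-y|$ and note that by \eqref{density} $f$ vanishes on a fixed portion of $B_r(x)$.

With the constant of \eqref{pointwise}, put $k(t)=C(1_\Omega M|\nabla u(t)|)\circ X(t)$. Then $\|k(t)\|_{L^2}\leq C\|\nabla u(t)\|_{L^2}$. By Fubini's theorem, for almost every $x$ the integral equation for $X(\cdot,x)$ holds and $X(t,x)$ is a Lebesgue point of $u(t)$ for almost every $t$. Let $F$ be the set of those $x$ for which, in addition,
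$$
\int_Ik(t,x)\,dt\leq\gamma.
$$
The constant $\gamma\in(0,\frac12]$ will be chosen in terms of $c_0$. The set $F$ contains almost all of $\R^2\setminus\Omega$, and $|\R^2\setminus F|\leq C\gamma^{-2}\delta^2$ by Chebyshev's inequality. For $x,y\in F$, Gronwall's lemma gives $|X(t,x)-X(t,y)|\leq3|x-y|$. Hence, whenever $X(t,x)$ and $X(t,y)$ are Lebesgue points of $u(t)$,
\begin{equation}\label{dtX}
|u(t,X(t,x))-u(t,X(t,y))|\leq3|x-y|\bigl(k(t,x)+k(t,y)\bigr).
\end{equation}
Integrating in time, we see that $X(t)-\id$ is $6\gamma$-Lipschitz on $F$.

\smallbreak\noindent\textbf{Step 2. An extension operator.}
Let
$$
F^*=\{x:|F\cap B_r(x)|\geq c_0|B_r(x)|\hbox{ for all }r>0\},\qquad O=\R^2\setminus F^*.
$$
The set $F^*$ is closed and contains $\R^2\setminus\Omega$, and $|F^*\setminus F|=0$ by the density theorem. Since $O\subset\{M1_{\R^2\setminus F}>\frac12\}$, we have $|O|\leq C\gamma^{-2}\delta^2$.

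Put $d(x)=\dist(x,F^*)$. For $x\in F^*$ let $m_x$ be the Dirac mass at $x$. For $x\in O$ let $m_x$ be the probability density proportional to
$$
y\mapsto(3d(x)-|x-y|)_+1_F(y).
$$
This function has integral at least $c_0\pi d(x)^3$, as one sees on the disc of radius $d(x)$ about a point of $F^*$ nearest to $x$. So $m_x\leq Cd(x)^{-2}1_{B_{3d(x)}(x)}$. The linear operator $\cE f(x)=\int f\,dm_x$ therefore satisfies $|\cE f|\leq CMf$ and is bounded on $L^2$.

We claim that if $|f(x)-f(y)|\leq|x-y|(k(x)+k(y))$ on a subset of $F$ of full measure, for some function $k\geq0$, then
\begin{equation}\label{ext}
|\cE f(x)-\cE f(y)|\leq C|x-y|\bigl(Mk(x)+Mk(y)\bigr)
\end{equation}
on a subset of $\R^2$ of full measure. We may assume $d(y)\leq d(x)$. If $|x-y|\geq d(x)/2$, any point of the support of $m_x$ is within $13|x-y|$ of any point of the support of $m_y$. Then \eqref{ext} follows by integrating the hypothesis against $m_x\otimes m_y$. If $|x-y|<d(x)/2$, then $d(y)\geq d(x)/2$, both densities vanish outside $F\cap B_{4d(x)}(x)$, and $|m_x-m_y|\leq C|x-y|d(x)^{-3}$. Hence
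$$
|\cE f(x)-\cE f(y)|\leq\frac{C|x-y|}{d(x)^3}\int_{F\cap B_{4d(x)}(x)}|f-\cE f(x)|\leq C|x-y|\,Mk(x).
$$
This proves the claim. By difference quotients, \eqref{ext} implies $\|\nabla\cE f\|_{L^r}\leq C\|k\|_{L^r}$ for $r=2$ and for $r=\infty$.

\smallbreak\noindent\textbf{Step 3. Proof of (a) and (b).}
Define
$$
\xi(t)=\cE(X(t)-\id)=\int_{t_0}^t\cE\bigl(u(\tau)\circ X(\tau)\bigr)\,d\tau.
$$
Then $Z=X$ outside $O$, and in particular $\xi=0$ outside $\Omega$. Steps 1 and 2 give $\|\nabla\xi\|_{L^\infty}\leq C\gamma$, and we fix $\gamma$ so that this is at most $\frac12$. By \eqref{dtX} they also give $\|\nabla\d_t\xi\|_{L^2}\leq C\|\nabla u\|_{L^2}$, while $\|\d_t\xi\|_{L^2}\leq C\|u\|_{L^2}$. Integration in time and interpolation prove (a) and the first part of (b).

The field $u-\tilde u$ vanishes almost everywhere outside $Z(t)(O)$, a set of measure at most $C\delta^2$. By the inequalities of Sobolev and H\"older,
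$$
\|u-\tilde u\|_{L^r}\leq C_r\|\nabla(u-\tilde u)\|_{L^{2r/(r+2)}}\leq C_r\delta^{\frac2r}\|\nabla u\|_{L^2}.
$$

\smallbreak\noindent\textbf{Step 4. Proof of (c).}
Let $\beta(t)=\|X(t)-Z(t)\|_{L^2}$. The mollification $f_\delta$ of $f$ at scale $\delta$ satisfies $\|f-f_\delta\|_{L^2}\leq C\delta\|\nabla f\|_{L^2}$ and $\|\nabla f_\delta\|_{L^\infty}\leq C\delta^{-1}\|\nabla f\|_{L^2}$. Consequently
\begin{equation}\label{fXZ}
\|f\circ X-f\circ Z\|_{L^2}\leq C(\delta+\delta^{-1}\beta)\|\nabla f\|_{L^2}.
\end{equation}
We have $\d_t(X-Z)=(u\circ X-u\circ Z)+(u-\tilde u)\circ Z$. Using \eqref{fXZ} with $f=u(t)$ and (b) with $r=2$, we obtain
$$
\beta(t)\leq C\int_t^{t_0}(\delta+\delta^{-1}\beta)\|\nabla u\|_{L^2}\,d\tau.
$$
Gronwall's lemma gives $\beta\leq C\delta^2$, and \eqref{fXZ} becomes (c).
\end{proof}

\subsection{Transport of divergence-free fields}\label{subs:transfer}
Composition with $Z$ or $Y$ does not preserve the divergence constraint. We restore it with the following projection.

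\begin{lemma}\label{proj}
There is a bounded linear operator $\cQ$ on $L^2(\Omega;\R^2)$ such that $\cQ f$ depends only on the distribution $\di f$ on $\R^2$, and $\cP=1-\cQ$ maps $H^1_0$ into $V$. For functions in $H_0^1$ it satisfies
\begin{align}
\|\nabla\cQ f\|_{L^r}&\leq C_r\|\di f\|_{L^r},\quad1<r<\infty,\label{Q1}\\
\|\cQ(\varphi\nabla^\perp\psi)\|_{L^2}&\leq C\|\nabla\varphi\|_{L^2}\|\nabla\psi\|_{L^2},\quad\hbox{if }\nabla\psi\in L^\infty,\label{Q2}\\
\|w\cdot\nabla\cP f-\cP(w\cdot\nabla f)\|_{L^2}&\leq C\|\nabla w\|_{L^2}\|\nabla f\|_{L^2},\quad\hbox{if }\nabla f\in L^p.\label{Q3}
\end{align}
\end{lemma}

\begin{proof}
Cover $\overline\Omega$ by finitely many open sets $U_i$ such that $\Omega_i=\Omega\cap U_i$ is star-shaped with respect to a disc. Take $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i=1$ on $\overline\Omega$, and test functions $\omega_i$ of integral one supported in these discs. By Costabel and McIntosh \cite[Section 3]{CM}, the Bogovski\u{\i} operator $\cB_i$ of $\Omega_i$ is a pseudodifferential operator with symbol locally in $S^{-1}_{1,0}$. It satisfies $\di\cB_if=f-\omega_i\int f$, preserves compactness of supports, and maps $C_c^\infty(\Omega_i)$ into $C_c^\infty(\Omega_i;\R^2)$. Since $\Omega$ is connected, there are $e_i\in C_c^\infty(\Omega;\R^2)$ with $\di e_i=\omega_i-\omega_1$. Put
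$$
\cB f=\sum_i\Bigl(\cB_i(\chi_if)+e_i\int\chi_if\,dx\Bigr),\qquad\cQ=\cB\di.
$$
Then $\cB$ has order $-1$ and a compactly supported kernel. It maps $C_c^\infty(\Omega)$ into $C_c^\infty(\Omega;\R^2)$, and $\di\cB f=f-\omega_1\int f$ for such $f$. By density this gives the mapping properties and \eqref{Q1}.

The operators $\cQ$ and $[\d_j,\cQ]$ have order zero, so they are Calder\'on--Zygmund operators \cite[Chapter VI]{Stein}. The commutator theorem of Coifman, Rochberg and Weiss \cite{CRW}, which holds for all such operators \cite{Grafakos}, gives
$$
\|[\cQ,\varphi]\|_{L^2\to L^2}\leq C\|\varphi\|_{BMO}\leq C\|\nabla\varphi\|_{L^2}.
$$
As $\cQ\nabla^\perp\psi=0$, we have $\cQ(\varphi\nabla^\perp\psi)=[\cQ,\varphi]\nabla^\perp\psi$, which proves \eqref{Q2}. Finally,
$$
w\cdot\nabla\cQ f-\cQ(w\cdot\nabla f)=\sum_j\bigl(w_j[\d_j,\cQ]f-[\cQ,w_j]\d_jf\bigr).
$$
The first term is bounded in $L^2$ by $C\|w\|_{L^4}\|f\|_{L^4}$, and \eqref{Q3} follows.
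\end{proof}

With $Z$ and $Y$ from Lemma \ref{flow}, we define linear maps $J_t^\pm:V\to V$ by
$$
J^+_ty=\cP(y\circ Y(t)),\qquad J^-_t\phi=\cP(\phi\circ Z(t)).
$$

\begin{lemma}\label{transfer}
For all $t\in I$ and $y,\phi\in V$,
\begin{align}
&\|\nabla J_t^\pm y\|_{L^r}\leq C\|\nabla y\|_{L^r},\quad 2\leq r\leq p,\label{J1}\\
&\|(J_t^+y)\circ X(t)-y\|_{L^2}+\|y\circ X(t)-J_t^-y\|_{L^2}\leq C\delta\|\nabla y\|_{L^2},\label{J2}\\
&|a_{\mu(t)}(J_t^+y,\phi)-a_{\bar\mu}(y,J_t^-\phi)|\leq C\delta^{2\theta}\|\nabla y\|_{L^p}\|\nabla\phi\|_{L^2},\label{J3}\\
&\|J_t^+y-y\|_{L^1}\leq C(\delta+\|\xi(t)\|_{L^2})\|\nabla y\|_{L^2}.\label{J4}
\end{align}
\end{lemma}

\begin{proof}
Estimate \eqref{J1} follows from \eqref{Q1}. Let $\id+\zeta$ be either $Z(t)$ or $Y(t)$. Then $\zeta=\xi$ or $\zeta=-\xi\circ Y$, so $\|\nabla\zeta\|_{L^r}\leq C\delta^{2/r}$ for $2\leq r\leq\infty$. Put $f=y\circ(\id+\zeta)$. By the chain rule, $\di y=0$ means that the product of the Jacobian matrix of $f$ with the adjugate of $\nabla(\id+\zeta)$ has trace zero. Written out, this is
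$$
\di f=\nabla f_2\cdot\nabla^\perp\zeta_1-\nabla f_1\cdot\nabla^\perp\zeta_2=\di(f_2\nabla^\perp\zeta_1-f_1\nabla^\perp\zeta_2).
$$
We apply \eqref{Q2} to the last expression, and \eqref{Q1} and H\"older's inequality with $\nabla\zeta\in L^{1/\theta}$ to the middle one. With $\frac1{p'}=1-\frac1p=\frac12+\theta$, we get
\begin{equation}\label{Qsmall}
\begin{gathered}
\|\cQ f\|_{L^2}\leq C\delta\|\nabla y\|_{L^2},\\
\|\nabla\cQ f\|_{L^2}\leq C\delta^{2\theta}\|\nabla y\|_{L^p},\qquad\|\nabla\cQ f\|_{L^{p'}}\leq C\delta^{2\theta}\|\nabla y\|_{L^2}.
\end{gathered}
\end{equation}
Hence it suffices to prove \eqref{J2}--\eqref{J4} with $\cP$ omitted from the definition of $J_t^\pm$.

Then \eqref{J2} is Lemma \ref{flow}(c), applied to $y\circ Y$ and to $y$. For \eqref{J3} we change variables by $Z$ in $a_{\mu(t)}(y\circ Y,\phi)$. We have $\mu(t)\circ Z=\bar\mu$ outside $O$, while $(\nabla Z)^{-1}$ and $\det\nabla Z$ differ from the identity matrix and from $1$ by at most $C|\nabla\xi|$. Therefore
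$$
|a_{\mu(t)}(y\circ Y,\phi)-a_{\bar\mu}(y,\phi\circ Z)|\leq C\int(1_O+|\nabla\xi|)|\nabla y||\nabla(\phi\circ Z)|\,dx,
$$
and the first factor has norm at most $C\delta^{2\theta}$ in $L^{1/\theta}$. Finally, the maps $\id+\lambda\xi$ with $0\leq\lambda\leq1$ are uniformly bi-Lipschitz, so
$$
\|y\circ Y-y\|_{L^1}\leq C\int_0^1\!\int|\xi(x)||\nabla y(x+\lambda\xi(x))|\,dx\,d\lambda\leq C\|\xi\|_{L^2}\|\nabla y\|_{L^2}.
$$
This proves \eqref{J4}.
\end{proof}

\subsection{Comparison with frozen coefficients}\label{subs:compare}
\textbf{The linear problem.}
A \emph{solution of the linear problem} on $I$, with datum $w_s\in L^2(\rho(s)\,dx)$, is a field $w\in L^2(I;V)$ with $\sqrt\rho\,w\in L^\infty(I;L^2)$ such that, for almost every $t$ and all $\phi\in V$,
\begin{equation}\label{L}
\int(\rho w)(t)\cdot\phi\,dx=\int\rho(s)w_s\cdot\phi\,dx+\int_s^t\Bigl(\int\rho w\cdot(u\cdot\nabla\phi)\,dx-a_\mu(w,\phi)\Bigr)d\tau.
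\end{equation}
We call it \emph{dissipative} if, for almost every $t\in I$,
\begin{equation}\label{EI}
\frac12|w(t)|^2_{\rho(t)}+\int_s^ta_\mu(w,w)\,d\tau\leq\frac12|w_s|^2_{\rho(s)}.
\end{equation}

\smallbreak\noindent\textbf{The frozen problem.}
A \emph{frozen solution} on $I$ is a function $z\in C^1(I;V)$ such that
\begin{equation}\label{frozen}
\int\bar\rho\,\d_tz\cdot\phi\,dx+a_{\bar\mu}(z,\phi)=0\quad\hbox{for all }\phi\in V,\ t\in I.
\end{equation}
With $h=|I|$ we measure it by
$$
[z]_I=\sup_{t\in I}\bigl(\|\nabla z\|_{L^2}+h^{\frac12}|\d_tz|_{\bar\rho}+h\|\nabla\d_tz\|_{L^2}\bigr).
$$
Note that $[z]_{I'}\leq[z]_I$ for $I'\subset I$. The stationary estimate \eqref{GN} with $g=-\bar\rho\,\d_tz$ gives
\begin{equation}\label{zp}
\sup_{t\in I}\|\nabla z\|_{L^r}\leq Ch^{\frac1r-\frac12}[z]_I,\qquad2\leq r\leq p.
\end{equation}

To construct frozen solutions when $\bar\rho$ may vanish, we give $V$ the inner product $a_{\bar\mu}$. The relation $a_{\bar\mu}(\cK y,\phi)=\int\bar\rho\,y\cdot\phi\,dx$ defines a bounded nonnegative self-adjoint operator $\cK$, and $|y|_{\bar\rho}$ is the norm of $\cK^{1/2}y$. For $t>0$ let $\cU(t)$ be the function $\sigma\mapsto e^{-t/\sigma}$ of $\cK$, with the value $0$ at $\sigma=0$. Then $\cU$ is smooth on $(0,\infty)$ and $\cK\cU'+\cU=0$, so $\cU(t)y$ solves \eqref{frozen}. By the spectral theorem,
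\begin{equation}\label{semigroup}
\begin{gathered}
\|\nabla\cU(t)y\|_{L^2}+t^{\frac12}|\cU'(t)y|_{\bar\rho}+t\|\nabla\cU'(t)y\|_{L^2}\leq C\|\nabla y\|_{L^2},\\
|\cU(t)y-y|_{\bar\rho}\leq Ct^{\frac12}\|\nabla y\|_{L^2}.
\end{gathered}
\end{equation}

\begin{proposition}[Comparison]\label{compare}
Let $\eps>0$ satisfy $\int_I\|\nabla u\|_{L^2}^2\,dt\leq\eps^2$, and construct $J_t^\pm$ with $\delta=\eps h^{1/2}$. Let $w$ be a dissipative solution of the linear problem with datum $w_s\in V$, let $z$ be a frozen solution on $I$, and put $v(t)=J_t^+z(t)$. Then
\begin{multline*}
h^{-\frac12}\esssup_I|w-v|_\rho+\Bigl(\fint_I\|\nabla(w-v)\|_{L^2}^2\,dt\Bigr)^{\frac12}\\
\leq Ch^{-\frac12}|w_s\circ X(s)-z(s)|_{\bar\rho}+C(\eps^{2\theta}+\eps^2)[z]_I.
\end{multline*}
\end{proposition}

\begin{proof}
Write $\omega=\eps^{2\theta}+\eps^2$, so that $\eps\leq\omega$ and $\eps^{1+2\theta}\leq\omega$. By \eqref{zp} and \eqref{J1},
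\begin{equation}\label{gain}
\delta^{2\theta}\bigl(\|\nabla z\|_{L^p}+\|\nabla v\|_{L^p}\bigr)\leq C\eps^{2\theta}[z]_I.
\end{equation}

\smallbreak\noindent\textbf{Step 1. The material derivative of $v$.}
The field $\hat z(t)=z(t)\circ Y(t)$ satisfies
\begin{equation}\label{chain}
\d_t\hat z+\tilde u\cdot\nabla\hat z=\d_tz\circ Y.
\end{equation}
Indeed, this is the chain rule once $\xi$ and $z$ are mollified in $x$. The mollified maps are uniformly bi-Lipschitz and converge uniformly. Hence the corresponding fields $\hat z$, $\tilde u$ and $\d_tz\circ Y$ converge strongly in $L^2(I\times\R^2)$, the gradients $\nabla\hat z$ converge weakly, and \eqref{chain} passes to the limit.

Since $\tilde u\in L^2(I;H^1_0)$ and $\nabla\hat z\in L^\infty(I;L^p)$, it follows that $v=\cP\hat z$ belongs to $L^\infty(I;V)\cap H^1(I;L^2)$. Its material derivative is
$$
\dot v:=\d_tv+u\cdot\nabla v=J_t^+\d_tz+R,\qquad R=(u-\tilde u)\cdot\nabla v+\tilde u\cdot\nabla\cP\hat z-\cP(\tilde u\cdot\nabla\hat z).
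$$
By Lemma \ref{flow}(b) with $r=1/\theta$, \eqref{gain} and \eqref{Q3},
\begin{equation}\label{Rbound}
\|R\|_{L^2}\leq C(1+\eps^{2\theta})\|\nabla u\|_{L^2}[z]_I.
\end{equation}

\smallbreak\noindent\textbf{Step 2. The residual.}
For $\phi\in V$ let $\cR_t(\phi)=\int\rho\dot v\cdot\phi\,dx+a_\mu(v,\phi)$. We change variables by $X(t)$ in the term containing $J_t^+\d_tz$, and subtract \eqref{frozen} tested with $J_t^-\phi$. This gives
\begin{align*}
\cR_t(\phi)={}&\int\rho R\cdot\phi\,dx+\int\bar\rho\bigl((J_t^+\d_tz)\circ X-\d_tz\bigr)\cdot(\phi\circ X)\,dx\\
&+\int\bar\rho\,\d_tz\cdot(\phi\circ X-J_t^-\phi)\,dx+a_{\mu(t)}(J_t^+z,\phi)-a_{\bar\mu}(z,J_t^-\phi).
\end{align*}
We have $|\phi\circ X|_{\bar\rho}=|\phi|_{\rho(t)}$. By \eqref{J2}, the second integral is at most $C\delta\|\nabla\d_tz\|_{L^2}|\phi|_{\rho(t)}$ and the third at most $C\delta|\d_tz|_{\bar\rho}\|\nabla\phi\|_{L^2}$. The last difference is estimated by \eqref{J3} and \eqref{gain}. With \eqref{Rbound} we obtain
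\begin{equation}\label{residual}
|\cR_t(\phi)|\leq C[z]_I\bigl(\alpha(t)|\phi|_{\rho(t)}+\omega\|\nabla\phi\|_{L^2}\bigr),
\end{equation}
where $\alpha=\eps h^{-1/2}+(1+\eps^{2\theta})\|\nabla u\|_{L^2}$ satisfies $\int_I\alpha\,dt\leq3\omega h^{1/2}$.

\smallbreak\noindent\textbf{Step 3. The relative energy.}
For almost every $t$, with $w(s)=w_s$,
\begin{align*}
\Bigl[\int\rho w\cdot v\,dx\Bigr]_s^t&=\int_s^t\Bigl(\int\rho w\cdot\dot v\,dx-a_\mu(w,v)\Bigr)d\tau,\\
\Bigl[\frac12\int\rho|v|^2\,dx\Bigr]_s^t&=\int_s^t\!\int\rho v\cdot\dot v\,dx\,d\tau.
\end{align*}
For $v\in H^1(I;V)$ these identities follow from \eqref{L} and from the density equation. They extend to $L^\infty(I;V)\cap H^1(I;L^2)$ by projecting $v$ onto the first $n$ eigenfunctions of the classical Stokes operator and using dominated convergence. Combining them with \eqref{EI}, we find
$$
\frac12|(w-v)(t)|^2_{\rho(t)}+\int_s^ta_\mu(w-v,w-v)\,d\tau\leq\frac12|w_s-v(s)|^2_{\rho(s)}-\int_s^t\cR_\tau(w-v)\,d\tau.
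$$
Let $\Xi=\esssup_I|w-v|_\rho+\|\nabla(w-v)\|_{L^2(I;L^2)}$, which is finite. By \eqref{residual},
$$
\Xi^2\leq C|w_s-v(s)|^2_{\rho(s)}+C\omega h^{\frac12}[z]_I\,\Xi.
$$
By \eqref{J2}, $|w_s-v(s)|_{\rho(s)}\leq|w_s\circ X(s)-z(s)|_{\bar\rho}+C\eps h^{1/2}[z]_I$. The proposition follows.
\end{proof}

\begin{corollary}\label{A1}
For $\eps$ and $w$ as in Proposition \ref{compare},
$$
\fint_I\|\nabla w\|_{L^2}^2\,dt\leq C(1+\eps)^4\|\nabla w_s\|_{L^2}^2.
$$
\end{corollary}

\begin{proof}
Take $z(t)=\cU(t-s+h)J_s^-w_s$. By \eqref{semigroup}, \eqref{J1} and \eqref{J2}, we have $[z]_I\leq C\|\nabla w_s\|_{L^2}$ and $|w_s\circ X(s)-z(s)|_{\bar\rho}\leq C(1+\eps)h^{1/2}\|\nabla w_s\|_{L^2}$. Now apply Proposition \ref{compare} and use $\|\nabla v\|_{L^2}\leq C[z]_I$.
\end{proof}

\subsection{The energy equality}\label{subs:energy}
To apply Proposition \ref{compare} with $w=u$, we must know that a weak solution is dissipative. In this subsection the constants may depend on the background and on the fields under consideration.

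\begin{lemma}\label{exist}
For every background on $I=[s,T]$ and every $w_s\in V$, the linear problem has a dissipative solution which belongs to $L^m(I;V)$ for some $m>2$.
\end{lemma}

\begin{proof}
Choose smooth divergence-free fields $u_n$, compactly supported in $I\times\Omega$, with $u_n\to u$ in $L^2(I;V)$. Let $\rho_n,\mu_n$ be transported by $u_n$, starting from smooth approximations of $\rho(s),\mu(s)$ with values in $[\rho^*/n,\rho^*]$ and $[\mu_*,\mu^*]$. By Theorem \ref{DL}, $(\rho_n,\mu_n)\to(\rho,\mu)$ in $C(I;L^1)$.

For these smooth coefficients, the Galerkin method and the test function $\d_tw_n$ give a solution $w_n\in L^\infty(I;V)\cap H^1(I;L^2)$ with datum $w_s$. It is weakly continuous in $V$ and satisfies the energy equality between any two times. Thus $g(t)=\|\nabla w_n(t)\|_{L^2}^2$ is bounded and lower semicontinuous. Corollary \ref{A1} gives a constant $A\geq1$, independent of $n$, such that
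$$
\int_{t}^{t'}g\,d\tau\leq A(t'-t)g(t)\quad\hbox{for all }s\leq t<t'\leq T.
$$
Let $\lambda\geq g(s)$. Every component of the relatively open set $\{g>\lambda\}$ has a left endpoint at which $g\leq\lambda$. Therefore $\int_{\{g>\lambda\}}g\leq A\lambda|\{g>\lambda\}|$. For $\sigma=1/(2A)$ we deduce
\begin{align*}
\int_Ig^{1+\sigma}&\leq g(s)^\sigma\int_Ig+\sigma\int_{g(s)}^\infty\lambda^{\sigma-1}\Bigl(\int_{\{g>\lambda\}}g\Bigr)d\lambda\\
&\leq A|I|\,g(s)^{1+\sigma}+\frac12\int_Ig^{1+\sigma}.
\end{align*}
Hence $(w_n)$ is bounded in $L^m(I;V)$ with $m=2+2\sigma$. Let $w$ be a weak limit. The coefficients converge strongly, so $w$ satisfies \eqref{L}. Also $\sqrt{\rho_n}\,w_n\rightharpoonup\sqrt\rho\,w$ and $\sqrt{\mu_n}\,Sw_n\rightharpoonup\sqrt\mu\,Sw$ in $L^2(I\times\Omega)$. We integrate the energy equality of $w_n$ against a nonnegative function of $t$ and obtain \eqref{EI} by lower semicontinuity.
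\end{proof}

From now on $(\rho,u)$ is a weak solution of \eqref{NS}, and the background is $(\rho,b(\rho),u)$. Let $\cT\subset(0,\infty)$ be the set of Lebesgue points of $t\mapsto u(t)\in V$.

\begin{proposition}\label{energy}
The equality \eqref{EE} holds for almost every $t$. For every $s\in\cT\cup\{0\}$ and $T>s$, $u$ is a dissipative solution of the linear problem on $[s,T]$ with datum $u(s)$, where $u(0)=u_0$.
\end{proposition}

\begin{proof}
\textbf{Step 1. A product rule.}
Let $w_1$ solve the linear problem on $I=[s,T]$. Let $w_2\in L^m(I;V)$, $m>2$, satisfy
$$
\frac d{dt}\int\rho w_2\cdot\phi\,dx=\int\rho w_2\cdot(u\cdot\nabla\phi)\,dx-\iota\,a_\mu(w_2,\phi)\quad\hbox{for all }\phi\in V,
$$
where $\iota\in\{1,-1\}$. We claim that, in the sense of distributions on $(s,T)$,
\begin{equation}\label{product}
\frac d{dt}\int\rho w_1\cdot w_2\,dx=-(1+\iota)\,a_\mu(w_1,w_2).
\end{equation}
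On $[t,t']$, test the equation for $w_1$ with $w_2(t')$ and the equation for $w_2$ with $w_1(t)$. Add the results, and subtract the density equation tested with $w_1(t)\cdot w_2(t')$. For $t,t'$ outside a null set this gives
\begin{align*}
\Bigl[\int\rho w_1\cdot w_2\,dx\Bigr]_t^{t'}={}&\int_t^{t'}\!\!\int\bigl((\rho u)(\tau)\cdot\nabla w_2(t')\bigr)\cdot\bigl(w_1(\tau)-w_1(t)\bigr)\,dx\,d\tau\\
&+\int_t^{t'}\!\!\int\bigl((\rho u)(\tau)\cdot\nabla w_1(t)\bigr)\cdot\bigl(w_2(\tau)-w_2(t')\bigr)\,dx\,d\tau\\
&-\int_t^{t'}\bigl(a_{\mu(\tau)}(w_1(\tau),w_2(t'))+\iota\,a_{\mu(\tau)}(w_2(\tau),w_1(t))\bigr)d\tau.
\end{align*}
Let $\frac1{m_1}=\frac12-\frac1m>0$. Interpolation between $L^\infty(I;L^2)$ and $L^2(I;L^4)$ shows that
\begin{equation}\label{rhou}
\rho u\in L^{m_1}(I;L^{m_2})\quad\hbox{for some }m_2>2.
\end{equation}
Put $t'=t+h$, divide by $h$ and let $h\to0$. We use H\"older's inequality, the embeddings $V\subset L^r$ for $r<\infty$, and the continuity of time translations in $L^2(I;V)$ and $L^m(I;V)$. The first two lines tend to zero in $L^1_{\rm loc}(s,T)$, and the third tends to the right-hand side of \eqref{product}.

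\smallbreak\noindent\textbf{Step 2. Uniqueness for the linear problem.}
Let $w_1$ be a solution with datum zero, and let $t_1\in(s,T)$ be a Lebesgue point of $w_1$. Reversing time and the sign of $u$ produces another background. Hence Lemma \ref{exist} gives a field $w_2\in L^m(s,t_1;V)$ as in Step 1, with $\iota=-1$ and with final datum $w_1(t_1)$. By \eqref{product}, $\int\rho w_1\cdot w_2\,dx$ is equal to a constant $c$ almost everywhere on $(s,t_1)$.

As a function with values in $V'$, $\rho w_2$ has a continuous representative, whose value at $t_1$ is $(\rho w_1)(t_1)$. Averaging over $(t_1-h,t_1)$ and letting $h\to0$, we get $c=|w_1(t_1)|_{\rho(t_1)}^2$. On the other hand, \eqref{L} and \eqref{rhou} give $\d_t(\rho w_1)\in L^{m/(m-1)}(I;V')$. Thus
$$
|c|\leq C(t-s)^{\frac1m}\|w_2(t)\|_{H^1}\quad\hbox{for almost every }t\in(s,t_1).
$$
Since $w_2\in L^m(s,t_1;V)$, this forces $c=0$. So $\rho w_1=0$ almost everywhere. Then \eqref{L} reduces to $a_\mu(w_1,\phi)=0$ for all $\phi\in V$, and $w_1=0$.

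\smallbreak\noindent\textbf{Step 3. Conclusion.}
For $s\in\cT$, $u$ solves the linear problem on $[s,T]$ with datum $u(s)\in V$. By Step 2 it coincides with the solution of Lemma \ref{exist}. It is therefore dissipative and belongs to $L^m(s,T;V)$ for some $m>2$. By \eqref{product} with $w_1=w_2=u$, the left-hand side of \eqref{EE} equals a constant $\frac12E'$ for almost every $t>0$.

Choose $y_j\in V$ with $|y_j-u_0|_{\rho_0}\to0$. A weak limit of the dissipative solutions with data $y_j$ is a dissipative solution with datum $u_0$, and by Step 2 it equals $u$. This settles the case $s=0$ and shows that $E'\leq E_0$. Conversely,
$$
|u(t)|^2_{\rho(t)}\geq2\int(\rho u)(t)\cdot y_j\,dx-|y_j|^2_{\rho(t)}.
$$
Letting $t\to0$ and then $j\to\infty$ gives $E'\geq E_0$.
\end{proof}

\subsection{Regularity of the velocity}\label{subs:reg}
We iterate Proposition \ref{compare} on intervals that shrink to their common endpoint $t_0$. The frozen problem and the flow $X$ are the same at every step. Only the bi-Lipschitz substitute changes.

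\begin{proposition}\label{epsreg}
There are constants $\eps_*\in(0,1]$ and $C$ with the following property. Let $t_0\in\cT$ and $0<h\leq t_0$, put $N^2=\fint_{t_0-h}^{t_0}\|\nabla u\|_{L^2}^2\,dt$, and assume that $hN^2\leq\eps_*^2$. Then
\begin{equation}\label{point}
\|\nabla u(t_0)\|_{L^r}\leq Ch^{\frac1r-\frac12}N\quad\hbox{for }2\leq r\leq q.
\end{equation}
Moreover, for $0<h'\leq h$,
\begin{equation}\label{osc}
\inf_{y\in V}\fint_{t_0-h'}^{t_0}\|u(t)-y\|_{L^1}\,dt\leq CN\bigl((h'/h)^\theta+(h')^{\frac12}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
We may assume $N>0$. We will choose $\eta\in(0,1)$, then $\Lambda\geq1$, and then $\eps_*\leq1/\Lambda$. Until these choices are made, constants $C$ do not depend on them.

\smallbreak\noindent\textbf{Step 1. The induction hypothesis.}
We construct intervals $I_k=[s_k,t_0]$, of lengths $h_k$ with $h_0=h$ and $h_k/4\leq h_{k+1}\leq h_k/2$, and frozen solutions $z_k$ on $I_k$. Put $\eps_k=\Lambda Nh_k^{1/2}\leq1$. We require that
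\begin{equation}\label{H1}
\int_{I_k}\|\nabla u\|_{L^2}^2\,dt\leq\eps_k^2.
\end{equation}
This allows us to define the maps $J^\pm_{k,t}$ on $I_k$ with $\delta_k=\eps_kh_k^{1/2}$. With $v_k(t)=J^+_{k,t}z_k(t)$ we also require that
\begin{equation}\label{H2}
e_k:=\Bigl(\fint_{I_k}\|\nabla(u-v_k)\|_{L^2}^2\,dt\Bigr)^{\frac12}\leq N(h_k/h)^\theta.
\end{equation}
Both conditions hold for $k=0$ with $z_0=0$.

\smallbreak\noindent\textbf{Step 2. The inductive step.}
Suppose that the construction has reached the index $k$. Choose $s_{k+1}\in\cT\cap[t_0-h_k/2,\,t_0-h_k/4]$ such that $\phi=(u-v_k)(s_{k+1})$ satisfies $\|\nabla\phi\|_{L^2}\leq2e_k$. Define
$$
y=J^-_{k,s_{k+1}}\phi,\qquad z_{k+1}(t)=z_k(t)+\cU(t-s_{k+1}+\eta h_{k+1})y.
$$
By \eqref{semigroup} and \eqref{J1},
\begin{equation}\label{increment}
[z_{k+1}-z_k]_{I_{k+1}}\leq C\eta^{-1}e_k\leq C\eta^{-1}N(h_k/h)^\theta.
\end{equation}
The same bound holds at the earlier steps. Summing the geometric series, we get
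\begin{equation}\label{zk}
[z_k]_{I_k}+[z_{k+1}]_{I_{k+1}}\leq C\eta^{-1}N.
\end{equation}
Consequently
$$
\Bigl(\fint_{I_{k+1}}\|\nabla u\|_{L^2}^2\,dt\Bigr)^{\frac12}\leq2e_k+C[z_k]_{I_k}\leq C_1\eta^{-1}N,
$$
with $C_1\geq1$ independent of $k$. We take $\Lambda=C_1/\eta$. Then \eqref{H1} holds for $k+1$.

At time $s_{k+1}$ we have
$$
u\circ X-z_{k+1}=(\phi\circ X-y)+(v_k\circ X-z_k)+(y-\cU(\eta h_{k+1})y).
$$
We estimate the first two terms by \eqref{J2} and the third by \eqref{semigroup}. At that time, therefore,
$$
|u\circ X-z_{k+1}|_{\bar\rho}\leq C\delta_k(e_k+[z_k]_{I_k})+C(\eta h_{k+1})^{\frac12}e_k.
$$
By Proposition \ref{energy} we may apply Proposition \ref{compare} on $I_{k+1}$ with $w=u$. Using \eqref{zk} and $\eps_k^{2\theta}\leq(\Lambda\eps_*)^{2\theta}(h_k/h)^\theta$, we obtain
$$
e_{k+1}\leq C\eta^{\frac12}e_k+C\eps_k^{2\theta}\eta^{-1}N\leq C_2\bigl(\eta^{\frac12}+\eta^{-1}(\Lambda\eps_*)^{2\theta}\bigr)N(h_k/h)^\theta.
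$$
Choose $\eta$ with $C_2\eta^{1/2}\leq\frac14$, and then $\eps_*$ with $C_2\eta^{-1}(\Lambda\eps_*)^{2\theta}\leq\frac14$. Since $4^{-\theta}\geq\frac12$, \eqref{H2} holds for $k+1$.

\smallbreak\noindent\textbf{Step 3. Passage to the limit.}
Let $2\leq r\leq q$. Since $q<p$, \eqref{zp}, \eqref{increment} and \eqref{J1} give
$$
\sup_{I_k}\|\nabla v_k\|_{L^r}\leq CN\sum_{j<k}h_j^{\frac1r-\frac12}(h_j/h)^\theta\leq CNh^{\frac1r-\frac12}\sum_{j\geq0}2^{-j(\frac1q-\frac1p)}.
$$
As $e_k\to0$ and $t_0\in\cT$, the averages $\fint_{I_k}\nabla v_k\,dt$ converge to $\nabla u(t_0)$ in $L^2$. Now \eqref{point} follows by lower semicontinuity.

Since $\theta<1$, \eqref{increment} also gives, for $t\in I_k$,
$$
\|\nabla(z_k(t)-z_k(t_0))\|_{L^2}\leq CNh_k\sum_{j<k}h_j^{-1}(h_j/h)^\theta\leq CN(h_k/h)^\theta.
$$
By \eqref{J4}, Lemma \ref{flow}(a) and Poincar\'e's inequality, $\|v_k-z_k\|_{L^1}\leq C\delta_kN\leq CNh_k^{1/2}$. Together with \eqref{H2}, these bounds prove \eqref{osc} for $h'=h_k$, with $y=z_k(t_0)$. For general $h'$ take $k$ with $h_{k+1}<h'\leq h_k$.
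\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Put $D(t)=\int_0^t\|\nabla u\|_{L^2}^2\,d\tau$. By Proposition \ref{energy}, $D\leq E_0/(2\mu_*)$.

\smallbreak\noindent\textbf{Step 1. The estimates for $t\in\cT$.}
Let $\tau_j$ be the first time at which $D=j\eps_*^2/2$. These times exist for $0\leq j\leq n$, where $n\leq CE_0$. Put $\tau_{n+1}=\infty$ and $l_j=\tau_j-\tau_{j-1}$. For $t\in\cT$ with $\tau_j<t\leq\tau_{j+1}$, let $s=\tau_{\max\{j-1,0\}}$. Then $D(t)-D(s)\leq\eps_*^2$, and \eqref{point} gives
\begin{equation}\label{local}
\|\nabla u(t)\|_{L^r}\leq C(t-s)^{\frac1r-1}(D(t)-D(s))^{\frac12},\qquad2\leq r\leq q.
\end{equation}
For $r=2$ and $1\leq j<n$ this shows that $\|\nabla u\|_{L^2}^2\leq C\eps_*^2/l_j$ almost everywhere on $(\tau_j,\tau_{j+1})$. Integrating over that interval, we find $l_j\leq C_3l_{j+1}$ with a constant $C_3\geq1$. For $j\geq1$ it follows that
$$
s=\sum_{1\leq i<j}l_i\leq nC_3^n\,l_j\leq e^{CE_0}(t-s).
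$$
Thus $t\leq2e^{CE_0}(t-s)$ in all cases, and \eqref{local} yields
\begin{equation}\label{global}
\|\nabla u(t)\|_{L^q}\leq Ce^{CE_0}t^{\frac1q-1}\min\{D(t),1\}^{\frac12}.
\end{equation}
This proves \eqref{est1}.

If $u_0\in V$, choose $t'\leq t$ with $D(t')=\min\{D(t),1\}$. Corollary \ref{A1} on $[0,t']$, with $w=u$ and $\eps=1$, gives $D(t')\leq Ct\|\nabla u_0\|_{L^2}^2$. Inserting this into \eqref{global} proves \eqref{est2}.

\smallbreak\noindent\textbf{Step 2. Continuity.}
Fix $0<\tau<T$, and take $q>2$, which Lemma \ref{Meyers} permits. There is $h\in(0,\tau)$ such that $D(t)-D(t-h)\leq\eps_*^2$ for all $t\in[\tau,T]$. By \eqref{osc}, the mean oscillation of $t\mapsto u(t)\in L^1(\Omega)$ over $[t_0-h',t_0]$ is $O((h')^\theta)$, uniformly for $t_0\in\cT\cap[\tau,T]$. The mean oscillation is continuous in $t_0$, so the same is true for every $t_0\in[\tau,T]$. By Campanato's criterion, $u\in C^\theta([\tau,T];L^1)$ after a modification on a null set.

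By Step 1, $u$ is also bounded on $[\tau,T]$ with values in $W^{1,q}\subset C^{1-2/q}(\overline\Omega)$. Interpolation between $L^1$ and $C^{1-2/q}$ proves (i). It follows that \eqref{EE} holds for every $t>0$. The estimates \eqref{est1} and \eqref{est2} extend to every $t>0$ by lower semicontinuity.
\end{proof}

\appendix
\section{The periodic and the whole plane cases}\label{app:T}
Let $\Omega=\T^2=\R^2/\mathbb Z^2$ or $\Omega=\R^2$, and replace $H_0^1$ by $H^1$ throughout. The definitions of weak solutions and of $p_*$ are otherwise unchanged.

\begin{theorem}\label{thm:T}
Let $\Omega=\T^2$ and $\rho_0\not\equiv0$, or let $\Omega=\R^2$ and $\inf\rho_0>0$. Then $p_*>2$ and the conclusions of Theorem \ref{thm} hold, the H\"older continuity being local in $x$ on $\R^2$. The constant in \eqref{est1} and \eqref{est2} depends only on $\rho^*,\mu_*,\mu^*$ and $q$.
\end{theorem}

\begin{proof}
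In both cases
\begin{equation}\label{Poincare}
\|f\|_{L^2}\leq C(\rho_0)\bigl(|f|_{\rho(t)}+\|\nabla f\|_{L^2}\bigr).
\end{equation}
We go through the places in Section \ref{proof} where the domain was used. The constant in \eqref{Poincare} enters only items (5) and (6), which do not affect \eqref{est1} and \eqref{est2}.

(1) In Lemma \ref{Meyers} only interior discs occur, and we use a stream function on each disc. On $\R^2$ all radii $R$ are allowed. On $\T^2$ we take $R_0=\frac14$. Testing \eqref{Stokes} with constants shows that $g$ has mean zero, so $\|\nabla z\|_{L^2}\leq C\|g\|_{L^2}$ still holds.

(2) Theorem \ref{DL} holds in both settings. The proof of Lemma \ref{flow} applies on $\R^2$ with $c_0=\frac12$. On $\T^2$ we apply it to periodic functions on $\R^2$, with norms and measures taken over one period. If $\delta\leq\delta_*$, a small absolute constant, then $|O|\leq\frac18$ and $|Z(t)(O)|\leq\frac12$. In this case $F^*\neq\emptyset$, and the Sobolev inequality of Step 3 is valid because $u-\tilde u$ vanishes on half of the torus. If $\delta>\delta_*$, we take $O=\T^2$ and $\xi(t)=\int_{t_0}^t\int_{\T^2}u\,dx\,d\tau$. Then (a)--(c) follow from the Sobolev--Poincar\'e inequality.

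(3) In Lemma \ref{proj} we take $\cQ=\nabla\Delta^{-1}\di$. The commutator theorem applies as before, and now $[\d_j,\cQ]=0$.

(4) On $\T^2$ we construct $\cU(t)$ on the subspace $\{y\in V:\int\bar\rho\,y\,dx=0\}$ and let it act as the identity on constant vectors. On $\R^2$ we let $\cU(t)$ be the self-adjoint semigroup defined by the closed form $a_{\bar\mu}$ on the closure of $V$ in $L^2(\bar\rho\,dx)$. In both cases the spectral theorem gives \eqref{semigroup}. In Step 3 of Proposition \ref{compare}, Fourier truncations replace the Stokes projections.

(5) In Lemma \ref{exist} we choose $\rho_n\geq\inf\rho_0$ on $\R^2$, and the coefficients converge in $C(I;L^1_{\rm loc})$. On $\T^2$ the masses of the $\rho_n$ converge to a positive number. Thus \eqref{Poincare} holds uniformly in $n$, and with the energy bound it turns the estimate for $\nabla w_n$ into one in $L^m(I;V)$. It also gives $w_1=0$ at the end of Step 2 of Proposition \ref{energy}, and the weak compactness used in Step 3.

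(6) In \eqref{J4} and \eqref{osc} we take the $L^1$ norm over a bounded set and let the constant depend on that set and on the solution. Where Step 3 of Proposition \ref{epsreg} uses Poincar\'e's inequality, we use \eqref{Poincare}. For $k\geq1$ the additional terms $|u-v_k|_\rho$ and $|z_k(t)-z_k(t_0)|_{\bar\rho}$ are at most $CNh_k^{1/2}$, by Proposition \ref{compare} and \eqref{zk}. Finally, $\|\xi\|_{L^2}\leq Ch_k^{1/2}\|u\|_{L^2(0,t_0;L^2)}$. So the mean oscillation is again $O((h')^\theta)$.
\end{proof}

Vacuum on the whole plane is not covered by Theorem \ref{thm:T}.

\section{An explicit example with piecewise-constant viscosity}\label{example}
We prove Theorem \ref{thm2}(ii) using a viscosity that is constant on concentric rings. Assume $0\in\Omega$, let $(r,\vartheta)$ be polar coordinates, and put $s=\log r$. Let $\mu=\mu(s)$ be $\ell$-periodic, equal to $\mu_*$ on $[0,\ell/2)$ and to $\mu^*$ on $[\ell/2,\ell)$. We look for a solution of $L_\mu\Phi=0$ of the form
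$$
\Phi=r\,y(s)\cos2\vartheta.
$$
Up to a rotation, $\cD\Phi$ has the components $\d_{rr}\Phi-r^{-1}\d_r\Phi-r^{-2}\d_{\vartheta\vartheta}\Phi$ and $2\d_r(r^{-1}\d_\vartheta\Phi)$. If $r\zeta(s)$ is the coefficient of $\cos2\vartheta$ in the Fourier series of $\psi\in C_c^\infty(\R^2)$, then
\begin{equation}\label{polar}
\int_{\R^2}\mu\,\cD\Phi\cdot\cD\psi\,dx=\pi\int_\R\mu\bigl((y''+3y)(\zeta''+3\zeta)+16y'\zeta'\bigr)\,ds.
\end{equation}
This leads to the following system, in which $y_1=y$:
\begin{equation}\label{ODE}
y_1'=y_2,\qquad y_2'=\mu^{-1}y_3-3y_1,\qquad y_3'=y_4+16\mu y_2,\qquad y_4'=-3y_3.
\end{equation}

The monodromy matrix of \eqref{ODE} is $1+\ell\mathcal M+O(\ell^2)$, where $\mathcal M$ is the average of the coefficient matrix over a period. The product of the averages of $\mu$ and $\mu^{-1}$ is $\frac14(K+K^{-1})^2$. Hence the eigenvalues of $\mathcal M$ solve
$$
(\lambda^2+3)^2=4(K+K^{-1})^2\lambda^2.
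$$
They are real and simple, and the smallest positive one is the number $\lambda_0$ in \eqref{upper}. For small $\ell$, the system \eqref{ODE} therefore has a nonzero real solution with $y_i(s+\ell)=e^{\lambda\ell}y_i(s)$, where $\lambda=\lambda(\ell)\in(0,1)$ tends to $\lambda_0$ as $\ell\to0$.

This solution decays exponentially as $s\to-\infty$, and so do $\zeta,\zeta',\zeta''$. Two integrations by parts show that \eqref{polar} vanishes. The Hessian of $\Phi$ is not identically zero, is bounded on each ring, and satisfies
$$
\nabla^2\Phi(e^\ell x)=e^{(\lambda-1)\ell}\nabla^2\Phi(x).
$$
Thus $\Phi\in H^2_{\rm loc}(\R^2)$ solves $L_\mu\Phi=0$, and $\nabla^2\Phi\notin L^p$ near the origin for $p\geq2/(1-\lambda)$.

Let $\chi$ be a smooth radial function, supported in a disc $B\subset\Omega$ centred at the origin and equal to $1$ near the origin, whose gradient is supported inside one ring on which $\mu$ is constant. Then $L_\mu(\chi\Phi)$ belongs to $C_c^\infty(B)$ and has mean zero. It therefore equals $-\nabla^\perp\cdot g$ for some $g\in C_c^\infty(B;\R^2)$. The field $z=\nabla^\perp(\chi\Phi)\in V$ solves \eqref{Stokes}, so \eqref{GN} fails for $p\geq2/(1-\lambda)$. Letting $\ell\to0$ proves \eqref{upper}.

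\begin{thebibliography}{HSWZ25}

\bibitem[AZ15]{AZ} H. Abidi and P. Zhang, \emph{On the global well-posedness of 2-D inhomogeneous incompressible Navier--Stokes system with variable viscous coefficient}, J. Differential Equations 259 (2015).

\bibitem[AF84]{AF} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984).

\bibitem[CF74]{CF} R. Coifman and C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974).

\bibitem[CRW76]{CRW} R. Coifman, R. Rochberg and G. Weiss, \emph{Factorization theorems for Hardy spaces in several variables}, Ann. of Math. 103 (1976).

\bibitem[CM10]{CM} M. Costabel and A. McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010).

\bibitem[CD08]{CD} G. Crippa and C. De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008).

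\bibitem[DM19]{DM} R. Danchin and P. B. Mucha, \emph{The incompressible Navier--Stokes equations in vacuum}, Comm. Pure Appl. Math. 72 (2019).

\bibitem[Des97]{Desjardins} B. Desjardins, \emph{Regularity results for two-dimensional flows of multiphase viscous fluids}, Arch. Rational Mech. Anal. 137 (1997).

\bibitem[DL89]{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem[FLW26]{FLW} X. Fan, B. L\"u and X. Wang, \emph{Hardy space and exponential decay of inhomogeneous Navier--Stokes system in $\R^2$}, arXiv:2610.04884.

\bibitem[Gal19]{Galdi} G. P. Galdi, \emph{On the energy equality for distributional solutions to Navier--Stokes equations}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem[GG23]{GG} F. Gancedo and E. Garc\'ia-Ju\'arez, \emph{Global regularity of 2D Navier--Stokes free boundary with small viscosity contrast}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 40 (2023).

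\bibitem[Gia83]{Giaquinta} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

\bibitem[Gra14]{Grafakos} L. Grafakos, \emph{Modern Fourier analysis}, third edition, Springer, 2014.

\bibitem[Haj96]{Hajlasz} P. Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. 5 (1996).

\bibitem[HSWZ25]{HSWZ} T. Hao, F. Shao, D. Wei and Z. Zhang, \emph{Global well-posedness of inhomogeneous Navier--Stokes equations with bounded density}, 2025.

\bibitem[HL20]{HL} Z. He and X. Liao, \emph{Solvability of the two-dimensional stationary incompressible inhomogeneous Navier--Stokes equations with variable viscosity coefficient}, arXiv preprint, 2020.

\bibitem[LZ24]{LZ} X. Liao and R. Zimmermann, \emph{Global-in-time well-posedness for the two-dimensional incompressible Navier--Stokes equations with freely transported viscosity coefficient}, arXiv:2409.06517.

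\bibitem[Lio96]{Lions} P.-L. Lions, \emph{Mathematical topics in fluid mechanics, Vol. 1: Incompressible models}, Oxford University Press, 1996.

\bibitem[LSZ18]{LSZ} B. L\"u, X. Shi and X. Zhong, \emph{Global existence and large time asymptotic behavior of strong solutions to the Cauchy problem of 2D density-dependent Navier--Stokes equations with vacuum}, Nonlinearity 31 (2018).

\bibitem[Mey63]{Meyers} N. G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem[Moo17]{Mooney} C. Mooney, \emph{Finite time blowup for parabolic systems in two dimensions}, Arch. Ration. Mech. Anal. 223 (2017).

\bibitem[N\v S91]{NecasSverak} J. Ne\v cas and V. \v Sver\'ak, \emph{On regularity of solutions of nonlinear parabolic systems}, Ann. Scuola Norm. Sup. Pisa 18 (1991).

\bibitem[PZ20]{PZ} M. Paicu and P. Zhang, \emph{Striated regularity of 2-D inhomogeneous incompressible Navier--Stokes system with variable viscosity}, Comm. Math. Phys. 376 (2020).

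\bibitem[PW26]{PW} Y. Peng and H. Wang, \emph{On regularity and stability results of global weak solutions to two-dimensional Navier--Stokes equations with density-dependent viscosity and vacuum}, arXiv:2611.12759.

\bibitem[Pre16]{pre16} \emph{Global regularity of two dimensional inhomogeneous incompressible Navier--Stokes equations with large data}, preprint, arXiv:1608.08432.

\bibitem[Ste93]{Stein} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem[YZZ26]{YZZ} B. Yuan, R. Zhang and P. Zhou, \emph{Global well-posedness of strong solutions to the Cauchy problem of 2D nonhomogeneous Navier--Stokes equations with density-dependent viscosity and vacuum}, arXiv:2601.22877.

\end{thebibliography}
\end{document}
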